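\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\begin{document}

\title{Beyond niveau sets in Green's sumset problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that niveau sets are far from extremal for the problem of finding linear subspaces in sumsets. For every small $\alpha>0$ and all large $n$ there is a set $A\subset\F_2^n$ of density at least $\alpha$ such that every subspace in $A+A$ has co-dimension at least $\alpha^{-c}\sqrt n$, where niveau sets give $O(\sqrt{n\log\alpha^{-1}})$. In $\Z/N\Z$ the method lowers Ruzsa's exponent $2/3$ to $1/2$ for progressions centred at the origin in difference sets of slowly decaying density, and we show that $1/2$ is the correct exponent there.
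\end{abstract}

\maketitle

\section{Introduction}

Bourgain \cite{Bou} discovered that the sumset of a dense set of integers contains remarkably long arithmetic progressions. For subsets of $\{1,\dots,N\}$ of fixed density, Green \cite{GreAP} found progressions of length $\exp(\Omega((\log N)^{1/2}))$, while the niveau sets of Ruzsa \cite{Ruz} show that there need be none longer than $\exp((\log N)^{2/3+o(1)})$. The model for this problem, proposed in \cite{GreFF}, asks for the largest subspace that $A+A$ must contain when $A\subset\F_2^n$ has density $\alpha$. Here, as in \cite{San}, subspaces are linear.

On the positive side, Sanders \cite{San} proved that $A+A$ contains a subspace of dimension $\Omega(\alpha n)$, and Hunter and Pohoata \cite{HP} obtained dimension $\Omega((n/\log^52\alpha^{-1})^{1/2})-1$, which is better for thin sets. On the negative side one has the niveau set \cite[Theorem 9.4]{GreFF}, which in this setting is a Hamming ball. If its density is $\alpha\le 1/4$ then the largest subspace in its sumset has co-dimension of order
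\begin{equation}\label{eqn.niveau}
\sqrt{n\log\alpha^{-1}}.
\end{equation}
This is still the best construction recorded in \cite{HP,JK}, and it is natural to ask whether it is essentially extremal. Our main result is that it is not: the dependence on the density can be improved exponentially.

\begin{theorem}\label{thm.poly}
For all $\epsilon>0$ there is some $c>0$ such that the following holds. If $n\ge 1/c$ and $\alpha\in(0,c]$, then there is a set $A\subset\F_2^n$ of density at least $\alpha$ such that every subspace in $A+A$ has co-dimension at least
\begin{equation*}
\min\{\alpha^{-c}\sqrt n,\ n^{2/3-\epsilon}\}.
\end{equation*}
\end{theorem}

This beats (\ref{eqn.niveau}) at every sufficiently small fixed density, and it gives an exponent of $n$ larger than $1/2$ as soon as $\alpha\le n^{-\Omega(1)}$. In particular no bound of the shape $\sqrt n\log^{O(1)}2\alpha^{-1}$ can hold, although polylogarithmic dependence on the density is the rule if one only asks for $99\%$ of a subspace (see \cite{KM}). For somewhat thinner sets the exponent goes all the way to $1$.

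\begin{theorem}\label{thm.quasi}
For all $\epsilon\in(0,1)$ there is some $C$ such that, for all sufficiently large $n$, there is a set $A\subset\F_2^n$ of density at least $\exp(-\log^Cn)$ for which every subspace in $A+A$ has co-dimension at least $n^{1-\epsilon}$.
\end{theorem}

\begin{theorem}\label{thm.dim}
Suppose that $\epsilon\in(0,1)$ and $\alpha\in[2^{-n},1/2]$. Then there is a set $A\subset\F_2^n$ of density at least $\alpha$ such that every subspace in $A+A$ has dimension $O_\epsilon((n/\log\alpha^{-1})^{1+\epsilon})$.
\end{theorem}

At density $2^{-n^{0.01}}$, for instance, the sumset of a niveau set contains a subspace of dimension $n-O(n^{0.505})$, whereas ours contains none of dimension $n^{0.995}$.

The idea behind these results is to define $A$ by equations in the wrong characteristic. It comes from work of Lubetzky and Stav \cite{LS} on index coding, and indeed Theorem \ref{thm.quasi} with the smaller density $2^{-n^{\epsilon}}$ is a translation of their main theorem into the language of sumsets. What is new in Theorem \ref{thm.poly} is a way of running many niveau sets through such a code, each in a randomly twisted position, so that their obstructions add up while their cost in density is shared.

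We now return to the integers. The analogue of a linear subspace is a centred progression $P_K(t):=\{jt:|j|\le K\}$. For $N$ prime let $\Lambda(N,\alpha)$ be the largest integer $K\le N$ such that, whenever $A\subset\Z/N\Z$ has density at least $\alpha$, the set $A-A$ contains $P_K(t)$ for some $t\ne0$. Ruzsa's exponent $2/3$ persists in the known constructions of thin sets: Croot, Ruzsa and Schoen \cite{CRS} give sets of density $N^{-\theta}$ whose sumsets have no progression longer than $\exp(\theta^{-2/3-o(1)})$. For centred progressions we reduce it to $1/2$.

\begin{theorem}\label{thm.upper}
For all $\epsilon\in(0,1)$ there is some $C$ such that, if $N\ge C$ is prime and $(\log\log N)^C\le\log\alpha^{-1}\le\log N$, then
\begin{equation*}
\log\Lambda(N,\alpha)\le C\left(\frac{\log N}{\log\alpha^{-1}}\right)^{1/2+\epsilon}.
\end{equation*}
\end{theorem}

The lower bounds of \cite{GreAP,CLS} say nothing at these densities, and their progressions are not centred. We therefore also prove a complement, using the ideas of Kelley and Meka \cite{KM}.

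\begin{theorem}\label{thm.lower}
There is an absolute $c>0$ such that, if $N$ is prime, $\alpha\in(0,1]$ and $\log2\alpha^{-1}\le c(\log N)^{1/13}$, then
\begin{equation*}
\log\Lambda(N,\alpha)\ge c\left(\frac{\log N}{\log^{11}2\alpha^{-1}}\right)^{1/2}.
\end{equation*}
\end{theorem}

Together the last two theorems determine the exponent.

\begin{corollary}\label{cor.sharp}
Suppose that $N\to\infty$ through the primes, and that $\log\alpha^{-1}$ grows faster than every power of $\log\log N$ and slower than every power of $\log N$. Then
\begin{equation*}
\Lambda(N,\alpha)=\exp((\log N)^{1/2+o(1)}).
\end{equation*}
\end{corollary}

Two things are not proved here. We do not decide whether co-dimension $O_\alpha(\sqrt n)$ is attainable when $\alpha$ is fixed, and our constructions say nothing about cosets or about uncentred progressions.

Theorems \ref{thm.poly} and \ref{thm.quasi} are proved in the next section, and each of the remaining theorems then has a section of its own. We finish with some remarks and questions. For a finite set $X$ we write $\P_X$ for the uniform probability measure on $X$.

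\section{Proof of Theorems \ref{thm.poly} and \ref{thm.quasi}}

There are two ingredients. For the first, let $p$ be an odd prime. By a \emph{$(J,R,D)$-family modulo $2p$} we mean vectors $u_i,v_i\in\F_2^R$ and $a_i,b_i\in\F_p^D$, for $1\le i\le J$, such that
\begin{equation}\label{eqn.match}
u_j\cdot v_i \textrm{ and } a_j\cdot b_i \textrm{ are both non-zero if and only if } i=j.
\end{equation}
If the two fields were the same then we should have $J\le RD$. That much larger families exist in mixed characteristic goes back to Frankl and Wilson \cite{FW}, Alon \cite{Alo} and Grolmusz \cite{Gro}, and the next lemma is a lopsided form of their construction.

\begin{lemma}\label{lem.family}
Suppose that $s\ge2$ is an integer, $p$ is the least prime greater than $s$, and $\eta\in(0,1)$. Then for all sufficiently large $J$ there is a $(J,R,D)$-family modulo $2p$ with
\begin{equation*}
R\le J^{1/s+\eta}\quad\textrm{and}\quad D=O_{s,\eta}(\log^{s-1}J).
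\end{equation*}
\end{lemma}

\begin{proof}
Let $h$ be the power of $2$ with $sh\le\frac{\eta}{2}\log_2J<2sh$, and put $k:=sh-1$ and $Q:=\lceil J^{1/k}\rceil$. Then $4^k\le J^\eta$ and $Q=O_\eta(1)$. Choose $J$ distinct words in $\{1,\dots,Q\}^k$, and let $e(i,j)$ be the number of positions in which the $i$th and $j$th words agree, so that $e(i,j)=k$ exactly when $i=j$.

Index the co-ordinates of $\F_2^R$ by the ways of choosing $h-1$ positions and a letter for each, and let $u_i=v_i$ be the indicator of the choices consistent with the $i$th word. Since $(h-1)/k\le1/s$ we have
\begin{equation*}
R=\binom{k}{h-1}Q^{h-1}\le2^k(2J^{1/k})^{h-1}\le J^{1/s+\eta}.
\end{equation*}
Moreover $u_j\cdot v_i$ is the parity of $\binom{e(i,j)}{h-1}$. By Lucas' theorem this is non-zero if and only if $e(i,j)=lh-1$ for some $l\in\{1,\dots,s\}$, and the case $l=s$ is the case $i=j$.

Now consider the $J\times J$ matrix over $\F_p$ with entries
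\begin{equation*}
\prod_{l=1}^{s-1}{(e(i,j)-(lh-1))}.
\end{equation*}
It vanishes whenever $i\ne j$ and $u_j\cdot v_i\ne0$, and its diagonal entries are $h^{s-1}(s-1)!\ne0$. It is an entrywise product of $s-1$ matrices of rank at most $kQ+1$, so it can be written as $(a_j\cdot b_i)_{i,j}$ with $D\le(kQ+1)^{s-1}$.
\end{proof}

The second ingredient is the niveau set, which we use in the form of a colouring. Given positive integers $\ell,w,r$, put $H:=(\F_2^w)^\ell$ and think of its elements as consisting of $\ell$ blocks. Define
\begin{itemize}
\item $y:H\to\{0,1\}^\ell$ to be the map recording which blocks have more than $w/2$ ones;
\item $\Sigma\subset H$ to be the set of vectors with fewer than $r$ zeros;
\item $E\subset H$ to be the set of vectors such that, in every block, the number of ones is within $r-1$ of $w/2$.
\end{itemize}

\begin{lemma}\label{lem.niveau}
With this notation the following hold.
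\begin{enumerate}
\item $\Sigma$ meets every subspace of $H$ of co-dimension less than $r$.
\item $y(x+\sigma)\ne y(x)$ whenever $x\notin E$ and $\sigma\in\Sigma$.
\item $\P_H(E)\le(2r/\sqrt w)^\ell$, and $E$ is empty if $\ell=w=r=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subspace of dimension $k$ projects onto some set of $k$ co-ordinates, and so contains a vector with at least $k$ ones; this gives (1). Adding $\sigma$ to a block with $\omega$ ones produces a block whose number of ones is within $r-1$ of $w-\omega$. If $|\omega-w/2|>r-1$ then this lies strictly on the other side of $w/2$, which gives (2). Finally, a block has any given number of ones with probability at most $1/\sqrt w$, and at most $2r-1$ integers are within $r-1$ of $w/2$; when $w=r=1$ there are none.
\end{proof}

We now combine the two.

\begin{proposition}\label{prop.main}
Suppose that there is a $(J,R,D)$-family modulo $2p$, that $\ell,w,r$ are such that $J\P_H(E)\le1/2$, and that $M\ge4\ell w$ and $n\ge RM$ are integers. Then there is a set $A\subset\F_2^n$ of density at least $p^{-\ell D}/2$ such that every subspace in $A+A$ has co-dimension at least
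\begin{equation*}
\min\left\{\frac M2,\frac{rJ}{4R}\right\}.
\end{equation*}
\end{proposition}

\begin{proof}
Replacing $A$ by $A\times\F_2^{n-RM}$ changes neither its density nor the least co-dimension of a subspace in its sumset. We may therefore work in the group $G$ of $M\times R$ matrices over $\F_2$.

Let $\phi_1,\dots,\phi_J:\F_2^M\to H$ be linear surjections, to be chosen shortly, and put $\pi_j(x):=\phi_j(xu_j)$ for $x\in G$. Since $u_j\ne0$ each $\pi_j:G\to H$ is a linear surjection, so at least half of the elements $x\in G$ have $\pi_j(x)\notin E$ for all $j$. Regarding the values of $y$ as row vectors over $\F_p$, define
\begin{equation*}
\Phi:G\to\F_p^{D\times\ell};\quad x\mapsto\sum_{j=1}^J{a_j\,y(\pi_j(x))}.
\end{equation*}
By the pigeonhole principle there is some $\Phi_0$ such that
\begin{equation*}
A:=\{x\in G:\Phi(x)=\Phi_0\textrm{ and }\pi_j(x)\notin E\textrm{ for all }j\}
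\end{equation*}
has density at least $p^{-\ell D}/2$.

We claim that for every $i$ and every $z\in\F_2^M$,
\begin{equation}\label{eqn.miss}
\phi_i(z)\in\Sigma\quad\textrm{implies}\quad zv_i^T\notin A+A.
\end{equation}
Indeed, if $x\in A$ then $\pi_j(x+zv_i^T)=\pi_j(x)+(u_j\cdot v_i)\phi_j(z)$, whence
\begin{equation*}
b_i^T\big(\Phi(x+zv_i^T)-\Phi(x)\big)=\sum_{j=1}^J{(a_j\cdot b_i)\Big(y\big(\pi_j(x)+(u_j\cdot v_i)\phi_j(z)\big)-y\big(\pi_j(x)\big)\Big)}.
\end{equation*}
By (\ref{eqn.match}) every term with $j\ne i$ vanishes. The term with $j=i$ is non-zero by (\ref{eqn.match}) and Lemma \ref{lem.niveau}(2). Thus $x+zv_i^T\notin A$, as claimed.

It remains to choose the maps $\phi_i$, and we take them to be independent and uniformly distributed among all linear surjections. Let $d$ be the largest integer less than $\min\{M/2,rJ/4R\}$, and fix a subspace $V\le G$ of co-dimension at most $d$. Then
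\begin{equation*}
V_i:=\{z\in\F_2^M:zv_i^T\in V\}
\end{equation*}
has co-dimension at most $d$ in $\F_2^M$. If $\phi_i(V_i)$ has co-dimension at least $r$ in $H$ then there are $r$ linearly independent functionals on $H$ whose compositions with $\phi_i$ vanish on $V_i$. For a fixed choice of functionals these compositions form a uniformly random independent $r$-tuple of functionals on $\F_2^M$, and so they all vanish on $V_i$ with probability at most $2^{(d-M)r}$. It follows that $\phi_i(V_i)$ has co-dimension at least $r$ with probability at most
\begin{equation*}
2^{\ell wr}2^{(d-M)r}\le2^{-rM/4}.
\end{equation*}
These events are independent as $i$ varies, there are at most $2^{dRM}$ choices for $V$, and $dRM<JrM/4$. We may therefore fix the maps so that for every such $V$ some $\phi_i(V_i)$ has co-dimension less than $r$. By Lemma \ref{lem.niveau}(1) there is then some $z\in V_i$ with $\phi_i(z)\in\Sigma$, and (\ref{eqn.miss}) shows that $V\not\subset A+A$.
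\end{proof}

Roughly speaking $r$ may be as large as $\sqrt{n/R}$, so the gain over a single niveau set is a factor of $J/R^{3/2}$. The case $s=2$ of Lemma \ref{lem.family} makes this a power of $J$, at a cost in density which is also a power of $J$.

\begin{proof}[Proof of Theorem \ref{thm.poly}]
Fix an integer $\ell\ge\max\{24,3/\epsilon\}$ and put $\eta:=1/\ell$; all constants in this proof may depend on $\ell$. Suppose that $J$ is sufficiently large and that $J\le n^{2/3}$. Lemma \ref{lem.family} provides a $(J,R,D)$-family modulo $6$ with $R\le J^{1/2+\eta}$ and $D=O(\log J)$. Put
\begin{equation*}
w:=\lfloor n/4\ell R\rfloor,\quad M:=4\ell w\quad\textrm{and}\quad r:=\lfloor\tfrac12\sqrt w\,(2J)^{-\eta}\rfloor.
\end{equation*}
Since $n/R\ge J^{1-\eta}$, both $w$ and $r$ are large. By Lemma \ref{lem.niveau}(3) we have $J\P_H(E)\le1/2$. Furthermore, using $\sqrt n\ge J^{3/4}$ in the first estimate,
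\begin{equation*}
M=\Omega(n/R)=\Omega(J^{1/4-\eta}\sqrt n)\quad\textrm{and}\quad\frac{rJ}{R}=\Omega\left(\frac{J^{1-\eta}\sqrt n}{R^{3/2}}\right)=\Omega(J^{1/4-5\eta/2}\sqrt n).
\end{equation*}
Proposition \ref{prop.main} now gives a set of density at least $3^{-\ell D}/2\ge J^{-C}$, for some constant $C$, such that every subspace in its sumset has co-dimension at least $J^{1/4-3\eta}\sqrt n$.

Take $J:=\lfloor\min\{\alpha^{-1/C},n^{2/3}\}\rfloor$, which is sufficiently large if $c$ is sufficiently small. The density is at least $\alpha$. According to which term attains the minimum, the co-dimension is at least $\alpha^{-1/(16C)}\sqrt n$ or at least $n^{2/3-2\eta}/2\ge n^{2/3-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.quasi}]
Apply Lemma \ref{lem.family} with $J:=n$, $s:=\lceil4/\epsilon\rceil$ and $\eta:=\epsilon/4$, so that $R\le n^{\epsilon/2}$. Then apply Proposition \ref{prop.main} with $\ell=w=r=1$ and $M:=\lfloor n/R\rfloor$. The resulting set has density $\exp(-O_\epsilon(\log^{s-1}n))$, and the co-dimension is at least $n/4R\ge n^{1-\epsilon}$.
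\end{proof}

\section{Proof of Theorem \ref{thm.dim}}

We intersect many random pull-backs of a low-dimensional example.

\begin{proof}[Proof of Theorem \ref{thm.dim}]
Put $\lambda:=n/\log_2\alpha^{-1}\ge1$, $\delta:=\epsilon/4$ and $m:=\lceil C_0\lambda^{1+\epsilon}\rceil$, where $C_0\ge9$ is large in terms of $\epsilon$. We shall arrange that $A+A$ contains no subspace of dimension $2m$, and so we may assume that $2m\le n$. By Theorem \ref{thm.quasi} there is a set $A_0\subset\F_2^m$ of density at least $2^{-m^\delta}$ such that every subspace in $A_0+A_0$ has co-dimension at least $d:=\lceil m^{1-\delta}\rceil$.

Let $g:=\lfloor2n/d\rfloor+1\le3n/d$, and choose linear maps $\psi_1,\dots,\psi_g:\F_2^n\to\F_2^m$ independently and uniformly at random. If $V\le\F_2^n$ has dimension $2m$, then a union bound over independent $d$-tuples of functionals shows that $\psi_i(V)$ has co-dimension at least $d$ with probability at most $2^{dm}2^{-2dm}$. There are at most $2^{2mn}$ such subspaces and $2mn<gdm$. Hence we may fix the maps so that for every such $V$ some $\psi_i(V)$ has co-dimension less than $d$.

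By averaging there are $z_1,\dots,z_g\in\F_2^m$ such that
\begin{equation*}
A:=\{x\in\F_2^n:\psi_i(x)+z_i\in A_0\textrm{ for all }i\}
\end{equation*}
has density at least $2^{-gm^\delta}$. Since $(1+\epsilon)(1-2\delta)\ge1$ we have $gm^\delta\le3n/m^{1-2\delta}\le n/\lambda$, so this density is at least $\alpha$. Finally $\psi_i(A+A)\subset A_0+A_0$ for all $i$, and therefore $A+A$ contains no subspace of dimension $2m$.
\end{proof}

\section{Proof of Theorem \ref{thm.upper}}

As in \cite{Ruz} we pull a subset of the torus $\T^m:=(\R/\Z)^m$ back along random frequencies. The point is that a long centred progression in $\T^m$ passes close to every point of a large subspace of the $2$-torsion, which allows us to import any example from $\F_2^m$. To see this we use Banaszczyk's transference theorem, in which $\lambda_i$ denotes the $i$th successive minimum in the Euclidean norm.

\begin{theorem}[{\cite[Theorem 2.1]{Ban}}]\label{thm.ban}
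Suppose that $\Delta$ is a lattice of full rank in $\R^k$ with dual $\Delta^*$. Then $\lambda_i(\Delta)\lambda_{k+1-i}(\Delta^*)\le k$ for $1\le i\le k$.
\end{theorem}

Fix positive integers $K$ and $d<m$, and put $\eta:=1/4m$. We call $\theta\in\T^m$ \emph{resonant} if there are $d$ linearly independent vectors $a\in\Z^m$ of Euclidean length at most $16m^3$ such that $a\cdot\theta$ is within $4m^2/K$ of an integer.

\begin{lemma}\label{lem.torsion}
Suppose that $\theta\in\T^m$ is not resonant. Then there is a subspace $V\le\F_2^m$ of co-dimension at most $d$ such that for each $v\in V$ there is an integer $j$ with $|j|\le K$ and $j\theta\in v/2+(-\eta,\eta)^m$ modulo $1$.
\end{lemma}

\begin{proof}
Lift $\theta$ to $\R^m$ and consider the mutually dual lattices
\begin{align*}
\Delta&:=\{(k/K,(k\theta-z)/\eta):(k,z)\in\Z\times\Z^m\},\\
\Delta^*&=\{(K(b+a\cdot\theta),-\eta a):(b,a)\in\Z\times\Z^m\}.
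\end{align*}
Among any $d+1$ independent vectors of $\Delta^*$ there are $d$ whose components $a$ are independent. Since $\theta$ is not resonant it follows that $\lambda_{d+1}(\Delta^*)>4m^2\ge(m+1)^2$. By Theorem \ref{thm.ban} there are independent vectors $x_1,\dots,x_{m+1-d}\in\Delta$ of length less than $1/(m+1)$.

Let $\Delta'$ be the set of points of $\Delta$ in their real span. This is a primitive sublattice, so the corresponding pairs $(k,z)$ reduce modulo $2$ to a subspace of $\F_2\times\F_2^m$ of dimension $m+1-d$. Let $V$ be the set of $v$ for which $(0,v)$ is in this subspace; then $\dim V\ge m-d$.

Every element of $\Delta'$ is congruent modulo $2\Delta'$ to some $\sum_i{c_ix_i}$ with all $|c_i|\le1$, and such a vector has length less than $1$. Hence for each $v\in V$ there are an even integer $k$ and some $z\equiv v\pmod2$ with $|k|<K$ and $|k\theta-z|<\eta$. Take $j:=k/2$.
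\end{proof}

\begin{proposition}\label{prop.transfer}
Suppose that $A_0\subset\F_2^m$ has density at least $\alpha_0>0$, and that every subspace in $A_0+A_0$ has co-dimension greater than the positive integer $d$. Then for every prime $N$ and every positive integer $g$ we have
\begin{equation*}
\Lambda(N,(\alpha_0/2)^g)<(48m^3)^{m+1}N^{1/(gd)}.
\end{equation*}
\end{proposition}

\begin{proof}
Note that $d<m$, since $0\in A_0+A_0$. Suppose that $K\le N$ is an integer at least as large as the right hand side. We construct a set of density at least $(\alpha_0/2)^g$ whose difference set contains no $P_K(t)$ with $t\ne0$.

Fix $t\ne0$ and choose $\xi\in(\Z/N\Z)^m$ uniformly at random. Any $d$ independent integer vectors of length at most $16m^3$ have a non-zero $d\times d$ minor, whose modulus is at most $(16m^3)^d<N$ by Hadamard's inequality. They therefore remain independent modulo $N$, and the corresponding residues $ta\cdot\xi$ are independent and uniform. Thus $t\xi/N\in\T^m$ is resonant with probability at most
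\begin{equation*}
(48m^3)^{md}\left(\frac{8m^2}{K}+\frac1N\right)^d\le\left(\frac{9m^2(48m^3)^m}{K}\right)^d<N^{-1/g}.
\end{equation*}
Taking $g$ independent samples and a union bound over $t$, we obtain $\xi_1,\dots,\xi_g$ such that for every $t\ne0$ some $t\xi_i/N$ is not resonant.

The set
\begin{equation*}
X:=\bigcup_{a\in A_0}{\left(a/2+[0,1/2-\eta]^m\right)}\subset\T^m
\end{equation*}
has measure at least $\alpha_0(1-2\eta)^m\ge\alpha_0/2$. Suppose that $v\in\F_2^m$ and that $X-X$ meets $v/2+(-\eta,\eta)^m$. Then for some $a,a'\in A_0$ every co-ordinate of $(a-a'-v)/2$ is at distance less than $1/2$ from an integer, which means that $v=a+a'\in A_0+A_0$.

By averaging there are $\omega_1,\dots,\omega_g\in\T^m$ such that
\begin{equation*}
A:=\{x\in\Z/N\Z:x\xi_i/N+\omega_i\in X\textrm{ for all }i\}
\end{equation*}
has density at least $(\alpha_0/2)^g$. If $P_K(t)\subset A-A$ with $t\ne0$, pick $i$ such that $\theta:=t\xi_i/N$ is not resonant. Then $j\theta\in X-X$ for all $|j|\le K$, so the subspace provided by Lemma \ref{lem.torsion} lies in $A_0+A_0$. This contradicts the hypothesis on $A_0$.
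\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.upper}]
Put $\lambda:=\log N/\log\alpha^{-1}\ge1$ and $m:=\lceil C_0\sqrt\lambda\rceil$, with $C_0$ large in terms of $\epsilon$. By Theorem \ref{thm.quasi}, applied with $\epsilon/2$, we may use Proposition \ref{prop.transfer} with $d\ge m^{1-\epsilon}$ and $\alpha_0/2=\exp(-\log^{C_1}m)$, where $C_1$ depends only on $\epsilon$. If $C$ is large enough then $m\le\log N$, and so $g:=\lfloor\log\alpha^{-1}/\log^{C_1}m\rfloor$ is positive. Since $(\alpha_0/2)^g\ge\alpha$, we conclude that
\begin{equation*}
\log\Lambda(N,\alpha)\le O(m\log m)+\frac{2\lambda\log^{C_1}m}{m^{1-\epsilon}}=O_\epsilon(\lambda^{1/2+\epsilon}).\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorem \ref{thm.lower}}

This is a density increment argument on Bohr sets, for which we follow the conventions of Schoen and Sisask \cite{SS}. Given a set $\Gamma$ of $d\ge1$ characters of $\Z/N\Z$ and $\rho\in(0,2]$, the set
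\begin{equation*}
B:=\{x:|\gamma(x)-1|\le\rho\textrm{ for all }\gamma\in\Gamma\}
\end{equation*}
is a Bohr set of rank $d$ and radius $\rho$, and it has size at least $(\rho/2\pi)^dN$. We write $B_\kappa$ for the result of multiplying the radius by $\kappa$. We call $B$ \emph{regular} if
\begin{equation*}
\big||B_{1+\kappa}|-|B|\big|\le12d|\kappa||B|\quad\textrm{whenever}\quad|\kappa|\le1/12d.
\end{equation*}
For any $B$ there is some $\kappa\in[1/2,1]$ with $B_\kappa$ regular. In particular, if $B$ is regular then there is a regular set $B^-:=B_\kappa$ with $\kappa\in[1/24d,1/12d]$, and $|B+B^-|\le2|B|$. Multiplication by a non-zero residue takes Bohr sets to Bohr sets and preserves rank, radius and regularity.

We need the following case of their almost-periodicity theorem.

\begin{theorem}[{\cite[Theorem 5.4]{SS}}]\label{thm.ss}
Suppose that $B$ is a regular Bohr set of rank $d$ and radius $\rho$, and that $T,W,Z$ are non-empty sets with $|T+B|\le M|T|$ and $\eta:=|W|/|Z|\le1$. Then for some $d'=O(\log^3(2/\eta)\log2M)$ there is a regular Bohr set $B'$, of rank at most $d+d'$ and radius $\Omega(\rho\eta^{1/2}/(d^2d'))$, such that
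\begin{equation*}
\big|\P_{t\in T,w\in W}(t+w+b\in Z)-\P_{t\in T,w\in W}(t+w\in Z)\big|\le1/100\quad\textrm{for all }b\in B'.
\end{equation*}
\end{theorem}

The next lemma uses the unbalancing and sifting steps of Kelley and Meka \cite{KM}, and the pigeonhole argument of Croot and Sisask \cite{CS}. To reach the exponent $1/2$ the rank must grow only linearly in $\log K$. We therefore sift in such a way that, of the two sets $T$ and $W$, only $T$ has a density depending on $K$.

\begin{lemma}[Increment lemma]\label{lem.inc}
Suppose that $K$ is an integer, $B$ is a regular Bohr set of rank $d\le K$ and radius $\rho$, and $A\subset B$ has $\P_B(A)=\alpha\ge2/K$. Write $L:=\log2\alpha^{-1}$. Then at least one of the following holds:
\begin{enumerate}
\item $P_K(t)\subset A-A$ for some $t\ne0$;
\item $N\le(K^{O(1)}/\rho)^d$;
\item $A$ has relative density at least $1.3\alpha$ on a translate of a regular Bohr set of rank at most $d+O(L^8\log K)$ and radius at least $\rho K^{-O(L)}$.
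\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa:=\alpha/(10^4d)$ and $f:=1_A-\alpha1_B$, and define
\begin{equation*}
F(s):=\frac{|A\cap(A-s)|}{\alpha^2|B|}\quad\textrm{and}\quad h(s):=\frac{1}{\alpha^2|B|}\sum_x{f(x)f(x+s)}.
\end{equation*}
By regularity $|B_{1+\kappa}\setminus B|\le\alpha|B|/800$. Expanding the definition of $h$ we get
\begin{equation}\label{eqn.close}
|1+h(s)-F(s)|\le1/100\quad\textrm{for all }s\in B_\kappa.
\end{equation}
Choose $\kappa'\in[\kappa/4K,\kappa/2K]$ with $B_{\kappa'}$ regular. If $|B_{\kappa'}|=1$ then we are in case (2), so we may assume that $|B_{\kappa'}|\ge2$, and also that (1) fails. Let $b,b'$ be independent uniform elements of $B_{\kappa'}$. They are distinct with probability at least $1/2$, so there is some $j\in\{1,\dots,K\}$ such that the random variable $\zeta:=j(b-b')\in B_\kappa$ has
\begin{equation*}
\P(F(\zeta)=0)\ge1/2K.
\end{equation*}
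Note that $N\nmid j$, because $F(0)>0$.

We first show that $F(\zeta)$ is sometimes large. Every power of $h$ is positive definite, so all moments of $h(\zeta)$ are non-negative. Expanding by the binomial theorem and keeping only the middle term, we see that for a suitable multiple $q=O(\log K)$ of $4$,
\begin{equation*}
\E(1+h(\zeta))^q\ge\binom{q}{q/2}\E h(\zeta)^{q/2}\ge\frac{2^q}{q+1}\cdot\frac{0.99^{q/2}}{2K}\ge1.7^q.
\end{equation*}
By (\ref{eqn.close}), $|1+h(\zeta)|$ is always at most $2/\alpha$, and it is at most $1.51$ unless $F(\zeta)\ge1.5$. Hence $\P(F(\zeta)\ge1.5)\ge\sigma:=(\alpha/2)^q$. Write $U:=\{jx:x\in B_{\kappa'}\}$, a regular Bohr set of rank $d$. Fixing a suitable value of $b'$ we obtain a set $S\subset B_\kappa$, contained in a translate $x_0+U$, such that $|S|\ge\sigma|U|$ and $F\ge1.5$ on $S$.

Next we sift. Put
\begin{equation*}
u(x):=\P_{s\in S}(x+s\in A)\quad\textrm{and}\quad Z:=\{x:u(x)\ge1.4\alpha\}.
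\end{equation*}
The support of $u$ lies in $B_{1+\kappa}$ and so has size at most $2|B|$, while $\E_{x\in A}u(x)=\alpha\E_{s\in S}F(s)\ge1.5\alpha$. For a $k$-tuple $\mathbf{s}$ of residues write $W(\mathbf{s}):=\bigcap_{i=1}^k{(A-s_i)}$. If $\mathbf{s}$ is uniform in $S^k$ then $\P(x\in W(\mathbf{s}))=u(x)^k$. By Jensen's inequality and the definition of $Z$ respectively,
\begin{equation*}
\E|W(\mathbf{s})|\ge\alpha|B|(1.5\alpha)^k\quad\textrm{and}\quad\E|W(\mathbf{s})\setminus Z|\le2|B|(1.4\alpha)^k.
\end{equation*}
Choose $k=O(L)$ with $\alpha\cdot1.5^k-200\cdot1.4^k\ge2$. Since $|W(\mathbf{s})|\le|B|$, the set
\begin{equation*}
\mathcal{G}:=\{\mathbf{s}\in S^k:|W(\mathbf{s})|-100|W(\mathbf{s})\setminus Z|\ge\alpha^k|B|\}
\end{equation*}
has size at least $\alpha^k|S|^k\ge(\alpha\sigma|U|)^k$.

The map $(\mathbf{s},t)\mapsto\mathbf{s}+(t,\dots,t)$ sends $\mathcal{G}\times U^-$ into $(x_0+U+U^-)^k$, a set of size at most $(2|U|)^k$. Consequently there is a tuple $\mathbf{z}$ and a set $T\subset U^-$ with $|T|\ge(\alpha\sigma/2)^k|U^-|$ such that $\mathbf{z}-(t,\dots,t)\in\mathcal{G}$ for all $t\in T$. Now $W(\mathbf{z}-(t,\dots,t))=W(\mathbf{z})+t$, so
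\begin{equation*}
|W(\mathbf{z})|\ge\alpha^k|B|\quad\textrm{and}\quad|(W(\mathbf{z})+t)\setminus Z|\le|W(\mathbf{z})|/100\quad\textrm{for all }t\in T.
\end{equation*}
Let $W$ be a subset of $W(\mathbf{z})$ of size $\lceil|W(\mathbf{z})|/2\rceil$. Then
\begin{equation*}
\alpha^k/4\le|W|/|Z|\le1\quad\textrm{and}\quad\P_{t\in T,w\in W}(t+w\in Z)\ge0.98.
\end{equation*}

Finally apply Theorem \ref{thm.ss} to the Bohr set $(U^-)^-$, whose radius is at least $\rho K^{-O(1)}$. We may take $M:=2(2/\alpha\sigma)^k$, so that $\log2M=O(L^2\log K)$, and we have $\log(2/\eta)=O(L^2)$ and $\eta\ge K^{-O(L)}$. We get a regular Bohr set $B'$ with the rank and radius described in (3), such that
\begin{equation*}
\P_{t\in T,w\in W,b\in B',s\in S}(t+w+b+s\in A)=\E_{t,w,b}u(t+w+b)\ge0.97\cdot1.4\alpha\ge1.3\alpha.
\end{equation*}
Fixing suitable $t$, $w$ and $s$ gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lower}]
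Write $L:=\log2\alpha^{-1}$ and $K:=\lceil\exp(c_1(\log N/L^{11})^{1/2})\rceil$, where $c_1$ is a small absolute constant. If $c$ is small enough in terms of $c_1$ then $2/\alpha\le K\le N$, and $K$ is as large as we please.

Given $A$ of density at least $\alpha$, begin with the regular Bohr set $\Z/N\Z$ of rank and radius $1$ defined by the trivial character. Apply Lemma \ref{lem.inc} repeatedly, in case (3) translating the set and intersecting it with the new Bohr set; this can only shrink its difference set. Case (3) can occur only $O(L)$ times. Throughout the process the rank is therefore $O(L^9\log K)$, which is at most $K$ because $L\le\log K$, and the radius is at least $K^{-O(L^2)}$. Case (2) would then give $\log N=O(L^{11}\log^2K)$, which is false for small $c_1$. Thus we finish in case (1).
\end{proof}

\section{Concluding remarks}

A polynomial dependence on the density is the most that Proposition \ref{prop.main} can give. If $I$ is a set of indices on which $b_i$ is constant, then (\ref{eqn.match}) forces $(u_j\cdot v_i)_{i,j\in I}$ to be the identity matrix, and hence $J/R\le p^D$. Since also $r=O(\sqrt n)$, the proposition never guarantees co-dimension beyond $O(\alpha^{-1}\sqrt n)$, where $\alpha$ is the density that it guarantees. In view of Theorem \ref{thm.poly}, the following seems to be the natural quantitative form of Green's problem.

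\begin{question}
If $A\subset\F_2^n$ has density $\alpha$, must $A+A$ contain a subspace of co-dimension $O(\alpha^{-O(1)}\sqrt n)$?
\end{question}

Theorem \ref{thm.poly} also has a consequence in the integers, at densities where the theorem of \cite{GreAP} applies. Given $\epsilon>0$, insert it into Proposition \ref{prop.transfer} with $g=1$ and $m=\lceil(\log N)^{2/3-2\delta}\rceil$, where $\delta$ is small in terms of $\epsilon$. This shows that
\begin{equation*}
\Lambda(N,(\log N)^{-\epsilon})\le\exp((\log N)^{2/3-\delta})
\end{equation*}
for all large primes $N$.

Lastly, the origin plays a real part in our constructions. The proof of (\ref{eqn.miss}) depends on many of the values $\pi_j(x)$ being left exactly as they were, and a coset of small co-dimension need not contain any of the matrices $zv_i^T$ which achieve this. We do not know whether this reflects a true difference between the two problems.

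\begin{question}
If $A\subset\F_2^n$ has density $\alpha$, must $A+A$ contain a coset of co-dimension $O(\sqrt n\log^{O(1)}2\alpha^{-1})$?
\end{question}

\begin{thebibliography}{CRS07}

\bibitem[Alo98]{Alo}
N.~Alon.
\newblock The Shannon capacity of a union.
\newblock {\em Combinatorica}, 18:301--310, 1998.

\bibitem[Ban93]{Ban}
W.~Banaszczyk.
\newblock New bounds in some transference theorems in the geometry of numbers.
\newblock {\em Math. Ann.}, 296:625--635, 1993.

\bibitem[Bou90]{Bou}
J.~Bourgain.
\newblock On arithmetic progressions in sums of sets of integers.
\newblock In {\em A tribute to Paul Erd\H{o}s}, pages 105--109. Cambridge Univ. Press, 1990.

\bibitem[C{\L}S13]{CLS}
E.~Croot, I.~{\L}aba, and O.~Sisask.
\newblock Arithmetic progressions in sumsets and $L^p$-almost-periodicity.
\newblock {\em Combin. Probab. Comput.}, 22:351--365, 2013.

\bibitem[CRS07]{CRS}
E.~Croot, I.~Z. Ruzsa, and T.~Schoen.
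\newblock Arithmetic progressions in sparse sumsets.
\newblock In {\em Combinatorial number theory}, pages 157--164. de Gruyter, 2007.

\bibitem[CS10]{CS}
E.~Croot and O.~Sisask.
\newblock A probabilistic technique for finding almost-periods of convolutions.
\newblock {\em Geom. Funct. Anal.}, 20:1367--1396, 2010.

\bibitem[FW81]{FW}
P.~Frankl and R.~M. Wilson.
\newblock Intersection theorems with geometric consequences.
\newblock {\em Combinatorica}, 1:357--368, 1981.

\bibitem[Gre02]{GreAP}
B.~J. Green.
\newblock Arithmetic progressions in sumsets.
\newblock {\em Geom. Funct. Anal.}, 12:584--597, 2002.

\bibitem[Gre05]{GreFF}
B.~J. Green.
\newblock Finite field models in additive combinatorics.
\newblock In {\em Surveys in combinatorics 2005}, pages 1--27. Cambridge Univ. Press, 2005.

\bibitem[Gro00]{Gro}
V.~Grolmusz.
\newblock Superpolynomial size set-systems with restricted intersections mod 6 and explicit Ramsey graphs.
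\newblock {\em Combinatorica}, 20:71--85, 2000.

\bibitem[HP23]{HP}
Z.~Hunter and C.~Pohoata.
\newblock On off-diagonal Ramsey numbers for vector spaces over $\F_2$.
\newblock arXiv:2309.02424, 2023.

\bibitem[JK26]{JK}
M.~Jaber and V.~M. Kumar.
\newblock Covering $\F_2^n$ with Hamming balls.
\newblock arXiv:2606.07918, 2026.

\bibitem[KM23]{KM}
Z.~Kelley and R.~Meka.
\newblock Strong bounds for 3-progressions.
\newblock arXiv:2302.05537, 2023.

\bibitem[LS09]{LS}
E.~Lubetzky and U.~Stav.
\newblock Nonlinear index coding outperforming the linear optimum.
\newblock {\em IEEE Trans. Inform. Theory}, 55:3544--3551, 2009.

\bibitem[Ruz91]{Ruz}
I.~Z. Ruzsa.
\newblock Arithmetic progressions in sumsets.
\newblock {\em Acta Arith.}, 60:191--202, 1991.

\bibitem[San11]{San}
T.~Sanders.
\newblock Green's sumset problem at density one half.
\newblock {\em Acta Arith.}, 146:91--101, 2011.

\bibitem[SS16]{SS}
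T.~Schoen and O.~Sisask.
\newblock Roth's theorem for four variables and additive structures in sums of sparse sets.
\newblock {\em Forum Math. Sigma}, 4:e5, 2016.

\end{thebibliography}

\end{document}
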